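# Symmetric for free: isomorphism of $p$-groups of class two in time $N^{O(\log\log N)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For odd $q$, we test isomorphism of $n$-dimensional algebras and of $n\times n\times n$ tensors over $\mathbb F_q$ in deterministic time $q^{O(n\log n)}$. For odd $p$, this gives an isomorphism test for $p$-groups of class two, exponent $p$ and order $N$ in time $N^{O(\log\log N)}$. The best earlier bounds known to us are $q^{\tilde O(n^{3/2})}$ and $N^{\tilde O(\sqrt{\log N})}$. The proof uses the multilinear-property idea of Klyachko and Milentyeva.

## 0. Introduction

Two groups of order $N$, given by multiplication tables, can be compared in time $N^{\log_2N+O(1)}$ by trying all images of a generating set [Mil78]. The $p$-groups of class two are commonly regarded as the main obstacle to doing much better. For them, the strongest result we know is the following.

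**Ivanyos–Mendoza–Qiao–Sun–Zhang theorem** [IMQSZ24]. *For odd $p$, isomorphism of $p$-groups of Frattini class two and order $N$ can be tested in time $N^{\tilde O(\sqrt{\log N})}$.*

A $p$-group has *Frattini class two* if its Frattini subgroup is central and elementary abelian. Groups of class two and exponent $p$ are examples. The underlying question is whether two $n\times n\times n$ tensors over $\mathbb F_q$ differ by changes of bases; many other isomorphism problems are equivalent to it [GrQ23]. Brute force takes time $q^{O(n^2)}$. Time $q^{O(n)}$ is enough for random instances [LiQ17]. In the worst case, the exponent 2 was first lowered by Sun [Sun23], and [IMQSZ24] reached $q^{\tilde O(n^{3/2})}$. We lower it to 1, up to a logarithm.

**Main theorem.** *Let $q$ be odd and $n\ge2$. There is a deterministic algorithm which, given two $n$-dimensional algebras over $\mathbb F_q$ with $k$ linear operators each, finds an isomorphism respecting the operators or reports that none exists, in time $q^{O(n\log n)}(k+1)^{O(1)}$.*

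The algebras need not be associative. The consequences for groups and tensors are in Section 6.

The starting point lies in another subject. By the Khukhro–Makarenko theorem [KhM07], a finite-index subgroup with a multilinear commutator law can be replaced by a characteristic one. Klyachko and Milentyeva [KlM15] isolated the reason: a monotone multilinear property on a lattice survives when we take the supremum in one argument and the infimum in the others. So a large object with such a property yields a large *symmetric* one. An isomorphism test need not guess the image of a symmetric object, and we use this as follows.

**A principle.** *If a tensor has a slice of large rank, then guessing the image of this slice simplifies the problem in proportion to the cost of the guess. If it has none, then it vanishes on a large symmetric pair of subspaces, and the problem simplifies for free.*

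The distinction between large and small ranks is due to Sun [Sun23], and canonical pairs of subspaces are already used in [IMQSZ24]. Our contribution is a way to repeat the principle at all scales. It has two ingredients: a weight that pays for all guesses (Section 2), and a description of the unipotent corrections that makes it unnecessary to enumerate them (Section 3). Treating a unipotent group layer by layer goes back to Luks [Luk92], and reducing a matrix problem block by block goes back to Belitskii (see [Srg00]). For the use of algebras with involution, see [BrW12] and [IvQ19].

Section 1 supplies the symmetric subspaces, and Sections 4 and 5 contain the algorithm.

Throughout, $p$ is an odd prime, and dimensions and ranks are taken over $\mathbb F_p$ unless stated otherwise. Linear maps act on forms by substitution: $T^g(x,y,z)=T(gx,gy,gz)$. We use Sims's algorithms for permutation groups [Ser03] and three further results. Each of these is a deterministic algorithm running in time polynomial in $p$ and the input size.

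- **(A)** [Rón90] One can find the radical of an associative $\mathbb F_p$-algebra, the simple factors of the quotient, and a composition series of a module.
- **(B)** [IvQ19] Given two finite sequences of bilinear forms on an $\mathbb F_p$-space, one can find an invertible substitution taking the first to the second, or report that none exists.
- **(C)** [IQS18] Given a space of bilinear forms on $Y\times Z$, one can find the maximum of $\dim P+\dim Q$ over the pairs of subspaces such that all these forms vanish on $P\times Q$. (This is the computation of noncommutative rank.)

## 1. The lattice of null pairs

Let $\mathcal M$ be a linear space of bilinear forms on $Y\times Z$. Call a pair of subspaces $(P,Q)$ *null* if all forms from $\mathcal M$ vanish on $P\times Q$. This property is monotone and bilinear. As in Lemma 1 of [KlM15], if $(P,Q)$ and $(P',Q')$ are null, then so are
$$(P+P',\,Q\cap Q')\qquad\text{and}\qquad(P\cap P',\,Q+Q').$$
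The total dimension of the four subspaces has not changed. Hence, as in the measuring argument of [ChD89], the null pairs maximising $\dim P+\dim Q$ form a lattice. The one with the largest $P$ is the *principal pair*. It is unique, so every isomorphism between spaces of forms respects it.

**Null-pair lemma.** *The principal pair $(P,Q)$ can be found in time $p^{O(\dim Y+\dim Z)}$. If all forms from $\mathcal M$ have rank at most $r$, then $\operatorname{codim}P+\operatorname{codim}Q\le4r$.*

**Proof.** A vector $y$ lies in $P$ if and only if the maximum in (C) is unchanged when $Z$ is replaced by the annihilator of $y$. So we can test all $y$. Then $Q$ is the annihilator of $P$.

The estimate is of a familiar kind (cf. [FoR04]); here is a proof valid for small fields. Let $B_0\in\mathcal M$ have the largest rank $r_0$, and let $P_1,Q_1$ be its left and right kernels. Suppose that $B\in\mathcal M$ has rank $s$ on $P_1\times Q_1$. On suitable subspaces of dimension $r_0+s$, the matrix of $B_0$ is $\operatorname{diag}(I_{r_0},0)$ and the lower right $s\times s$ block of $B$ is invertible. Let $S$ be the Schur complement of this block. Then
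$$2r_0\ge\operatorname{rk}B+\operatorname{rk}(B_0+B)\ge 2s+\operatorname{rk}S+\operatorname{rk}(I+S)\ge2s+r_0.$$
So $s\le r_0/2$. Repeating the argument on $P_1\times Q_1$, we reach a null pair with both codimensions at most $r+r/2+\dots\le2r$. ∎

## 2. Frames and their weight

Let $\mathcal S=\mathbb F_p\times\mathcal S^+$ be a finite semisimple algebra with an involution $*$ preserving both factors. Put
$$L=\{l\in\mathcal S:\ l^*l=1\text{ and the first coordinate of }l\text{ is }1\}.$$
The minimal $*$-stable factors of $\mathcal S^+$ are called *classes*, and $L$ is the direct product of their unitary groups. The simple module of the factor $\mathbb F_p$ is called *trivial*.

A simple module $R$ has the form $F^m$, where $F$ is its endomorphism field. Write $m(R)=m$ and $e(R)=\dim F$. The dual space $R^*$ is a simple module under $(a\ell)(y)=\ell(a^*y)$.

A bilinear form $B$ on a pair of modules is *balanced* if $B(ay,z)=B(y,a^*z)$ for all $a\in\mathcal S$. For simple $R$ and $R'$, this says that $B$ defines a module homomorphism $R\to R'^*$. Thus the space $\operatorname{Bal}(R,R')$ of balanced forms has dimension $0$ or $e(R)$. Its nonzero members are nondegenerate, and all its members are $L$-invariant. Put
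$$\operatorname{dist}B=\min\{\operatorname{rk}(B-b):\ b\in\operatorname{Bal}(R,R')\}.$$

A *frame* on a space $X$ consists of such an algebra $\mathcal S$, a flag $0=X_0<\dots<X_h=X$, and a structure of a simple $\mathcal S$-module on each *piece* $Y_\alpha=X_\alpha/X_{\alpha-1}$. We choose a splitting $X=\bigoplus Y_\alpha$, so that $\mathcal S$ acts on $X$. Let $U$ be the group of all maps that preserve the flag and induce the identity on each piece. The *group of the frame* is $G=UL$. It does not depend on the splitting.

The *weight* of the frame is
$$\operatorname{wt}\mathcal S=\sum_R\dim R\cdot\log_2\bigl(2m(R)\bigr),$$
where $R$ runs over the isomorphism types of simple modules.

Call the frame *large* if $m(R)\ge100$ for every nontrivial $R$. In this case **$L$ spans $\mathcal S$**. Indeed, a class is either $\operatorname{End}_FR$ with the adjoint involution of a symmetric, alternating or Hermitian form, or $\operatorname{End}_FR\times\operatorname{End}_FR^*$ with the factors interchanged. In the latter case, give $R\oplus R^*$ the hyperbolic form. If $\xi^*=-\xi$ and $\xi^2=0$, then $1+\xi\in L$. Products of two such $\xi$ give every rank-one element $a$ of the class for which the images of $a$ and $a^*$ are distinct orthogonal isotropic lines. These elements generate the class as a ring.

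Consequently, in a large frame, simple $\mathcal S$-modules are simple $L$-modules and $L$-invariant bilinear forms are balanced.

A *mark* $\mu$ is an object of one of two kinds. To each mark we attach a $*$-subalgebra $\mathcal S_\mu$ containing the stabiliser of $\mu$ in $L$.

- The mark is a subspace $P$ of a nontrivial piece. We put $P^l=l^{-1}P$ and $\mathcal S_P=\{a:\ aP\subseteq P,\ a^*P\subseteq P\}$.
- The mark is a bilinear form $B$ on a pair of nontrivial pieces. Then $\mathcal S_B$ consists of all $a$ such that both $a$ and $a^*$ commute with the map $R\to R'^*$ defined by $B$.

If $P$ is proper and nonzero, or $B$ is not balanced, then $\mathcal S_\mu\ne\mathcal S$.

A mark defines a *refined frame*. Its algebra is $\mathcal S_\mu/\operatorname{rad}\mathcal S_\mu$, with the distinguished factor $\mathbb F_p$ given by the trivial module. Its flag comes from $\mathcal S_\mu$-composition series of the old pieces. Its group $G_\mu$ need not lie in $G$, but
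$$\nu l\in G_\mu\quad\text{whenever }\nu\in U,\ l\in L,\ \mu^l=\mu.\tag{1}$$
Let $\Delta_\mu$ be the old weight minus the new weight.

**Weight lemma.** *We always have $\Delta_\mu\ge0$. If $B$ is a non-balanced form on $R\times R'$ and $m(R)\ge4$, then $\Delta_B\ge e(R)$ and $\Delta_B\ge\frac14\operatorname{dist}B$.*

**Proof.** Let $\mathcal W\subseteq\mathcal S_\mu$ be a Wedderburn complement to the radical. Decompose each simple $\mathcal S$-module $R$ into simple $\mathcal W$-modules $S$. If $S$ occurs in $R$, then the corresponding factor of $\mathcal W$ contains $m(S)$ orthogonal conjugate idempotents, which act on $R=F^{m(R)}$ by nonzero $F$-linear maps. Hence $m(S)\le m(R)$.

Every type $S$ occurs a total of $k_S\ge1$ times in all the modules $R$ together. Therefore
$$\Delta_\mu=\sum_R\ \sum_{S\text{ a summand of }R}\dim S\cdot\log_2\frac{m(R)}{m(S)}+\sum_S(k_S-1)\dim S\cdot\log_2\bigl(2m(S)\bigr),\tag{2}$$
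and all terms are nonnegative.

Now let $\mu=B$, $m=m(R)$ and $e=e(R)$. If $\Delta_B\ge\frac14\dim R$, both inequalities hold. Suppose that $\Delta_B<\frac14\dim R$. By (2), the summands of $R$ with $m(S)\le m/2$ have total dimension at most $\Delta_B$. So some summand $S$ has $m(S)>m/2$, and only one type $S$ can have this property.

Let $\varepsilon$ be the identity of the corresponding factor $\mathcal W_S$. Its $m(S)$ idempotents have rank one over $F$, so $\dim\varepsilon R=e\,m(S)>\frac12\dim R$. If $k_S\ge2$, the second sum in (2) is at least $\frac12\dim\varepsilon R>\frac14\dim R$, which is impossible. Thus $k_S=1$ and $\varepsilon R=S$. Comparing dimensions gives $\mathcal W_S=\operatorname{End}_F(\varepsilon R)$. Also, $\operatorname{codim}\varepsilon R\le\Delta_B$.

The map $\varphi\colon R\to R'^*$ defined by $B$ commutes with $\mathcal W$. If $R'^*\not\cong R$, then $\varepsilon R'^*=0$ because $k_S=1$, so $\varphi$ vanishes on $\varepsilon R$. If $R'^*\cong R$, then $\varphi$ is an $F$-scalar on $\varepsilon R$. In both cases $B$ agrees with a balanced form on $\varepsilon R\times R'$. Hence $\operatorname{dist}B\le\Delta_B$. Since $B$ is not balanced, $\varepsilon R$ is a proper $F$-subspace, and so $\Delta_B\ge e$. ∎

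**Transport lemma.** *Given two marks $\mu,\mu'$ on the same pieces, we can find $l\in L$ with $\mu^l=\mu'$, or report that none exists, in time polynomial in $p$ and $\dim\mathcal S$.*

**Proof.** On the space $Z=\mathcal S^+$, consider the coordinates of the bilinear map $(x,y)\mapsto x^*y$. Their isometries are exactly the left multiplications by elements of $L$: if $g$ is an isometry and $l=g(1)$, then $l^*l=1$ and $l^*g(y)=y$.

Each nontrivial piece is a quotient of the module $Z$. If the marks are forms, pull them back to $Z$, add them to the system and apply (B).

If the marks are subspaces, they must have the same codimension $c$. Pull them back to $Z$ and extend the system by zero to $Z\oplus\mathbb F_p^c$. For each mark, add a form that pairs $Z$ with $\mathbb F_p^c$ and whose left kernel in $Z$ is the pulled-back subspace. An isometry preserves the radical $\mathbb F_p^c$ of the first system and induces a required element $l$ on the quotient. Conversely, any such $l$ extends to an isometry. Apply (B) again. ∎

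## 3. Unipotent corrections

Fix a large frame, and let $T=(T_c)$ be a finite sequence of trilinear forms on $X$. Its *blocks* are the restrictions of the forms $T_c$ to the products $Y_\alpha\times Y_\beta\times Y_\gamma$. Order the blocks lexicographically by $(c,\alpha,\beta,\gamma)$.

In the space $\mathcal Q$ of all trilinear forms on a given block, define the subspace $\operatorname{Bal}$ as follows.

- If all three pieces are trivial, then $\operatorname{Bal}=\mathcal Q$.
- If exactly one piece is trivial, then $\operatorname{Bal}$ consists of the balanced forms on the other two.
- Otherwise $\operatorname{Bal}=0$.

Suppose that the first $j$ blocks of $T$ are balanced, and let $t\in\mathcal Q$ be the next block. Let $T^\flat$ have the same first $j$ blocks and be zero elsewhere. It is $L$-invariant. Let $U_j$ consist of those $\nu\in U$ that do not change the first $j$ blocks of $T^\flat$.

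An element $\nu\in U_j$ changes the next block by a term $\delta(\nu)$, which depends on the first $j$ blocks only. The map $\delta\colon U_j\to\mathcal Q$ is an $L$-equivariant homomorphism, so its image $D$ is an $L$-submodule.

Suppose that $T'=T^{\nu l}$, with $\nu\in U$ and $l\in L$, has the same first $j$ blocks as $T$. Then $\nu\in U_j$, and the next block $t'$ of $T'$ satisfies
$$t'\in t^l+D.\tag{3}$$

Generators of $U_j$, the space $D$, and preimages under $\delta$ can be computed in time $p^{O(\dim X)}$ per block. To do this, regard $U_j$ as a permutation group on $X$, and find the kernel of $\delta$ one coordinate at a time, passing to subgroups of index at most $p$.

For a block with three nontrivial pieces, let $\mathcal C\subseteq\mathcal Q$ be the span of the *contractions*
$$\ell(x)b(y,z),\qquad\ell(y)b(x,z),\qquad\ell(z)b(x,y),$$
where $\ell$ is linear and $b$ is balanced.

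**Correction lemma.**

1. *If exactly two pieces of the block are nontrivial, we can compute an $L$-equivariant linear map $\pi\colon\mathcal Q\to\mathcal Q$ such that $\pi(D)\subseteq\operatorname{Bal}$ and $v-\pi(v)\in D$ for all $v\in\mathcal Q$.*
2. *If all three pieces are nontrivial, then $D\subseteq\mathcal C$.*

**Proof of 1.** Write $X=X^0\oplus X^+$, the sums of the trivial and the nontrivial pieces. The element $(1,-1)\in L$ acts trivially on $\mathcal Q$. Since $U_j$ has odd order, its centraliser $C$ in $U_j$ satisfies $\delta(C)=D$. Elements of $C$ preserve both $X^0$ and $X^+$.

Let $C^0$ consist of the elements of $C$ that are the identity on $X^0$, and put $D^0=\delta(C^0)$. As $[C,L]\subseteq C^0$, the group $L$ acts trivially on $D/D^0$. We claim that $D^0$ has an $L$-invariant complement in $\mathcal Q$.

Substituting a basis vector of a trivial piece into one argument of some $T^\flat_c$ gives a balanced form $b$ on $X^+$. An element of $U$ that is the identity on $X^0$ and preserves $X^+$ belongs to $C^0$ exactly when it preserves each such $b$ on certain products of flag subspaces of $X^+$. These products are determined by $j$.

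Write the element on $X^+$ as $\nu=(1+\xi)(1-\xi)^{-1}$ with $\xi$ strictly triangular. Put $b_\xi(y,z)=b(\xi y,z)+b(y,\xi z)$. For $y'=(1-\xi)^{-1}y$ and $z'=(1-\xi)^{-1}z$ we have
$$b(\nu y,\nu z)-b(y,z)=2b_\xi(y',z').$$
So $\nu\in C^0$ if and only if the forms $b_\xi$ vanish on the specified blocks. In that case $\delta(\nu)$ is the relevant block of $2b_\xi$, for one of the forms $b$. Thus $D^0$ is the image of a linear space of operators $\xi$ under a linear map.

Let $\Sigma$ be the algebra of symmetric tensors in $\mathcal S\otimes\mathcal S$. It is semisimple, being a corner of the skew group algebra $(\mathcal S\otimes\mathcal S)\rtimes\mathbb Z/2$. Let $a\otimes a'$ act on forms by $B\mapsto B(a\,\cdot,a'\cdot)$ and on operators by $\xi\mapsto a'^*\xi a$. Since $b$ is balanced,
$$b(a'^*\xi ay,z)=b(\xi ay,a'z),\qquad b(y,a'^*\xi az)=b(a'y,\xi az).$$
Hence the maps $\xi\mapsto b_\xi$ commute with $\Sigma$, and $D^0$ is a $\Sigma$-submodule of $\mathcal Q$.

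By solving linear equations, find a $\Sigma$-linear projection $\pi$ with kernel $D^0$. It commutes with $L$, because $l\otimes l\in\Sigma$. The forms in $\pi(D)$ are $L$-invariant and therefore balanced.

**Proof of 2.** Extend scalars to $\overline{\mathbb F}_p$, and define $\bar U_j$, $\bar L$ and $\bar D\supseteq D$ in the same way. It suffices to show that each $d\in\bar D$ is a combination of contractions.

Take mutually orthogonal self-adjoint idempotents $\varepsilon_1,\varepsilon_2,\varepsilon_3\in\bar{\mathcal S}^+$. Put
$$\sigma_i=1-2\varepsilon_i\in\bar L,\qquad E=(1-\sigma_1)(1-\sigma_2)(1-\sigma_3).$$
On a common eigenvector in a piece, at most one $\sigma_i$ acts as $-1$. So $E$ annihilates every module $\operatorname{Hom}(\bar Y_\alpha,\bar Y_\beta)$. The group $\bar U$ has an $\bar L$-stable series whose factors are sums of such modules. Hence $E$ is nilpotent on the section $\bar D$. But $E^2=8E$ and $p$ is odd, so $E\bar D=0$. It follows that
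$$d(\varepsilon_1x,\varepsilon_2y,\varepsilon_3z)=0.\tag{4}$$

Restrict $d$ to $R_1\times R_2\times R_3$, where the $R_i$ are simple summands of the extended pieces. Identify isomorphic modules. Let $b_{ik}$ span the balanced forms on $R_i\times R_k$; it is either zero or a perfect pairing. We claim that $d$ vanishes on all *orthogonal* triples, that is, whenever
$$b_{12}(x,y)=b_{13}(x,z)=b_{23}(y,z)=0.$$

The vectors orthogonal to two given vectors are spanned by those lying outside the span of these two. Applying this to $x$, $y$, $z$ in turn, we may assume that the triple is linearly independent.

If $b(x,x)\ne0$ for a balanced form $b$, take the orthogonal projection onto $\langle x\rangle$. Otherwise choose a vector $x'$ in the dual module that pairs nontrivially with $x$ and is orthogonal to $y$ and $z$, and take the orthogonal projection onto $\langle x,x'\rangle$. In both cases we get a self-adjoint idempotent that fixes $x$ and kills $y$ and $z$. Continue in its kernel with $y$ and $z$. Now (4) proves the claim.

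We use the following fact three times: a bilinear form that vanishes wherever $b$ vanishes is a scalar multiple of $b$.

First, on the vectors orthogonal to $x$ we have $d(x,\cdot,\cdot)=\ell(x)b_{23}$. If $b_{23}\ne0$, then $\ell$ is linear, as we see by restricting to the vectors orthogonal to two values of $x$. If $b_{23}=0$, take $\ell=0$. After subtracting this contraction, $d$ vanishes whenever $b_{12}(x,y)=b_{13}(x,z)=0$.

Next, fix $z$. In the same way we subtract a contraction $\ell'(z)b_{12}(x,y)$, after which $d$ vanishes whenever $b_{13}(x,z)=0$. Finally, fixing $y$ gives $d=\ell''(y)b_{13}(x,z)$. ∎

## 4. A cheap guess or a free subspace

We keep the assumptions and notation of Section 3.

**Step lemma.** *Suppose that $t\notin D+\operatorname{Bal}$. From $T$ we can construct a mark $\mu$ with $\mathcal S_\mu\ne\mathcal S$. From any $T'$ with the same first $j$ blocks we can construct a list of at most $p^{500\Delta_\mu}$ marks, which contains $\mu^l$ whenever $T'=T^{\nu l}$ with $\nu\in U$, $l\in L$. Given $D$, both constructions take time $p^{O(\dim X)}$, apart from a polynomial in $\dim\mathcal S$.*

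**Proof.** At least one piece of the block is nontrivial. In each case below we use (3). If a construction is undefined for $t'$, the list is empty.

**Case 1: exactly one piece is nontrivial, or all three are and $t\in\mathcal C$.** In the first situation put $\mathcal C=\mathcal Q$. In both, $\mathcal C$ is a sum of simple modules dual to nontrivial pieces, and it contains $D$. So there is a homomorphism $\psi\colon\mathcal C\to Y^*$, where $Y$ is such a piece, with $\psi(D)=0$ and $\psi(t)\ne0$. It is found by linear algebra over $\mathcal S$. Take $\mu=\ker\psi(t)$, a proper nonzero subspace of $Y$. The list consists of $\ker\psi(t')$ alone.

**Case 2: exactly two pieces are nontrivial.** Take $\mu=\pi(t)$. This form is not balanced, since $t-\pi(t)\in D$. The list is $\pi(t')+\operatorname{Bal}$. By the weight lemma, it has at most $p^{\Delta_\mu}$ members.

It remains to treat $t\notin\mathcal C$ on three nontrivial pieces. Rename them $Y_1,Y_2,Y_3$, permuting the arguments so that $a=\dim Y_1$ is the least dimension. Put $\mathcal B_{ik}=\operatorname{Bal}(Y_i,Y_k)$. Since the frame is large,
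$$\dim\mathcal B_{12},\ \dim\mathcal B_{13}\le e(Y_1)\le a/100.$$
By (3) and the correction lemma, $t'=t^l+d$ with $d\in\mathcal C$.

**Case 3: $\operatorname{dist}t(u,\cdot,\cdot)>a/20$ for some $u\in Y_1$.** In the simple factor of $\mathcal S$ acting on $Y_1$, choose an idempotent $\varepsilon$ of rank one over its centre with $\varepsilon u=u$. Put $\theta=1-\varepsilon^*$ and
$$\mu(y,z)=t(u,\theta y,\theta z).$$
On each piece, $\varepsilon^*$ has rank at most $e(Y_1)$. Hence $\operatorname{dist}\mu\ge a/20-a/50=0.03a$. The weight lemma gives $3a\le400\Delta_\mu$ and $\dim\mathcal B_{23}\le\Delta_\mu$.

The list consists of all forms
$$t'(u',\theta'y,\theta'z)+b(\theta'y,\theta'z),\qquad\theta'=1-\varepsilon'^*,$$
where $u'\in Y_1$, the element $\varepsilon'$ is a rank-one idempotent of the same factor, and $b\in\mathcal B_{23}$. There are at most $p^a\,p^{2a}\,|\mathcal B_{23}|\le p^{401\Delta_\mu}$ of them.

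To see that $\mu^l$ is in the list, take $u'=l^{-1}u$ and $\varepsilon'=l^{-1}\varepsilon l$. Then $\mu^l(y,z)=t^l(u',\theta'y,\theta'z)$. Every balanced form $b$ satisfies $b(u',\theta'y)=b((1-\varepsilon')u',y)=0$. So only the contractions of the first type contribute to $d(u',\theta'y,\theta'z)$, and their contribution is $b(\theta'y,\theta'z)$ for some $b\in\mathcal B_{23}$.

**Case 4: $\operatorname{dist}t(u,\cdot,\cdot)\le a/20$ for all $u\in Y_1$.** Call a form $v\in\mathcal Q$ *thin* if $\operatorname{dist}v(u,\cdot,\cdot)\le a/10$ for all $u$. Nonzero members of $\mathcal B_{23}$ have rank at least $a$. So, for thin $v$, the nearest balanced form $\lambda(u)$ is unique. It is additive in $u$, since $\lambda(u+u')-\lambda(u)-\lambda(u')$ has rank at most $3a/10$.

Put $v_0(x,y,z)=v(x,y,z)-\lambda(x)(y,z)$. Define a form on $Y_1\times(Y_2\oplus\mathcal B_{13})\times(Y_3\oplus\mathcal B_{12})$ by
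$$\hat v\bigl(x,(y,b),(z,b')\bigr)=v_0(x,y,z)+b(x,z)+b'(x,y).$$
Take the principal pair $(\hat P,\hat Q)$ of the space of slices $\hat v(x,\cdot,\cdot)$. Let $P(v)\subseteq Y_2$ and $Q(v)\subseteq Y_3$ be its projections.

The null-pair lemma, applied to $v_0$, gives
$$\operatorname{codim}\hat P+\operatorname{codim}\hat Q\le2a/5+a/50<a.$$
Hence $P(v)$ and $Q(v)$ are nonzero. If $P(v)=Y_2$ and $Q(v)=Y_3$, then $\hat P$ and $\hat Q$ contain graphs of linear maps $Y_2\to\mathcal B_{13}$ and $Y_3\to\mathcal B_{12}$. The vanishing of $\hat v$ on these graphs says that $v\in\mathcal C$. As $t\notin\mathcal C$, one of $P(t)$ and $Q(t)$ is proper and nonzero. Take it as $\mu$.

Write $d=d_1+d_2$, where $d_1$ has balanced slices and
$$d_2(x,y,z)=\kappa(y)(x,z)+\kappa'(z)(x,y)$$
for linear maps $\kappa\colon Y_2\to\mathcal B_{13}$ and $\kappa'\colon Y_3\to\mathcal B_{12}$. The slices of $d_2$ have rank at most $a/50$. Therefore $t'$ is thin and $t'_0=t_0^l+d_2$.

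So $\hat{t'}$ is obtained from $\hat t$ by applying $l$ and the substitutions $(y,b)\mapsto(y,b+\kappa(y))$ and $(z,b')\mapsto(z,b'+\kappa'(z))$. Principal pairs correspond under these maps, and the two substitutions do not affect the projections. Thus $P(t')=P(t)^l$ and $Q(t')=Q(t)^l$, and a one-element list suffices. ∎

## 5. Proof of the main theorem

Let $q=p^f$. Identify both algebras with one $\mathbb F_q$-space $A$, and let $A^*$ be its dual over $\mathbb F_p$. Put $X=\langle w\rangle\oplus A\oplus A^*$ and write its vectors as $x=(x_0,x_1,x_2)$. Encode an algebra by the trilinear forms
$$x_0y_0z_0,\qquad z_2(x_1\cdot y_1),\qquad x_0\,z_2(\varphi y_1).$$
Here $\varphi$ runs over the identity, multiplication by a fixed generator of $\mathbb F_q$, and the $k$ given operators.

Consider an equivalence of two such systems that fixes $w$. It preserves $A\oplus A^*$, the radical of the first form. It then preserves the pairing $z_2(y_1)$, so it acts on $A$ by some $g$ and on $A^*$ by the inverse transpose. The other forms say exactly that $g$ is an isomorphism of $\mathbb F_q$-algebras with operators.

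The initial frame has the flag $0<\langle w\rangle<\langle w\rangle\oplus A<X$ and the algebra
$$\mathcal S=\mathbb F_p\times\operatorname{End}_{\mathbb F_q}A\times\operatorname{End}_{\mathbb F_q}A^*,$$
with transposition interchanging the last two factors. Its group contains all the maps just described. Its weight is $1+2nf\log_2(2n)$. Every later frame refines this flag and keeps $\langle w\rangle$ trivial, so all maps used below fix $w$.

The algorithm maintains a frame, a system $T$ equivalent to the first input, and a list of systems $T'$ equivalent to the second input. All equivalences are recorded. It preserves the following property:

$(*)$ *If the algebras are isomorphic, then some member of the list equals $T^g$ with $g\in G$.*

Initially the list consists of the second input. One round of the algorithm runs as follows.

**The frame is not large.** Choose a class with $m<100$, and let $e$ be the dimension of its field. Its unitary group has at most $p^{2em^2}\le p^{200em}$ elements. Replace each $T'$ by all its images under this group. Delete the class from $\mathcal S$, and split its pieces into trivial one-dimensional pieces. Property $(*)$ is preserved, and the weight drops by at least $em$.

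**The frame is large.** Scan the blocks in order, keeping the first $j$ blocks of $T$ balanced and equal to those of every $T'$.

Suppose that $t\in D+\operatorname{Bal}$. Then $t^l-t\in D$ for all $l\in L$. By (3), we may discard every $T'$ with $t'-t\notin D$. Apply elements of $U_j$ to $T$ and to each remaining $T'$ so that their next blocks become the same balanced form. Then continue the scan.

Suppose that $t\notin D+\operatorname{Bal}$. Apply the step lemma. For each $T'$ and each mark $\mu'$ in its list, use the transport lemma to find $l_0$ with $\mu^{l_0}=\mu'$. If it exists, put $T'^{\,l_0^{-1}}$ in the new list. Pass to the frame refined by $\mu$, and end the round. If $T'=T^{\nu l}$ and $\mu'=\mu^l$, then $ll_0^{-1}$ fixes $\mu$. So $(*)$ is preserved, by (1).

If the scan passes the last block, every surviving $T'$ equals $T$. If there is a survivor, the recorded equivalences give an isomorphism. If there is none, the algebras are not isomorphic, by $(*)$.

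It remains to estimate the time. Each completed round decreases $\dim\mathcal S$, so there are at most $1+2n^2f$ of them. The frames depend only on $T$. A round that lowers the weight by $\Delta\ge0$ multiplies the length of the list by at most $p^{500\Delta}$. Hence the length never exceeds
$$p^{500(1+2nf\log_2(2n))}=q^{O(n\log n)}.$$
Since $\dim X=2nf+1$, one round takes time $q^{O(n)}(k+1)^{O(1)}$ per member of the list. This proves the theorem. ∎

## 6. Groups, tensors, and cubic forms

**Group theorem.** *For odd $p$, isomorphism of $p$-groups of Frattini class two and order $N$, given by multiplication tables, can be tested deterministically in time $N^{O(\log\log N)}$. In particular, this holds for groups of class two and exponent $p$.*

**Proof.** Let $W$ be the Frattini subgroup of such a group $H$, and let $V=H/W$. Commutation induces a bilinear map $V\times V\to W$. Since $p$ is odd, taking $p$th powers induces a linear map $V\to W$. These maps determine a presentation of $H$. So two such groups are isomorphic if and only if their pairs of maps are isomorphic.

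Regard $V\oplus W$ as an algebra whose multiplication is the first map. Give it two operators: the second map and the projection onto $V$. This algebra is computed in time $N^{O(1)}$ and has dimension $n=\log_pN$. The main theorem gives time $p^{O(n\log n)}\le N^{O(\log\log N)}$. ∎

**Tensor theorem.** *For odd $q$, the following can be tested deterministically in time $q^{O(n\log n)}$:*

1. *isomorphism of $n\times n\times n$ tensors over $\mathbb F_q$ under three independent changes of basis;*
2. *equivalence of trilinear forms on $\mathbb F_q^n$ under one change of basis;*
3. *equivalence of cubic forms in $n$ variables, if the characteristic exceeds three.*

**Proof.** For 1, view a tensor as a bilinear map $V_1\times V_2\to V_3$. It makes $V_1\oplus V_2\oplus V_3$ an algebra, and we take the three projections as operators.

For 2, give $V\oplus V^*\oplus\mathbb F_q$ the three projections and the product
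$$(x,\xi,\lambda)(y,\eta,\lambda')=\bigl(0,\ T(x,y,\cdot),\ \eta(x)+\lambda\lambda'\bigr).$$
An isomorphism fixes the nonzero idempotent of the last summand. It therefore acts on $V^*$ by the inverse transpose of its action on $V$, and so it is the same as an equivalence of the forms.

Assertion 3 follows from 2 by polarisation. ∎

Two questions remain open here. We do not treat characteristic two, since oddness of $p$ is used in (B) and in both parts of the correction lemma. Nor do we reach polynomial time for groups. That would follow from removing the factor $\log n$, which enters through the weight: a class may be halved $\log_2n$ times, with a new guess at each halving.
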